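\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}\renewcommand{\AA}{\mathbb A}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}
\newcommand{\fo}{\mathfrak o}\newcommand{\fa}{\mathfrak a}\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}\newcommand{\fS}{\mathfrak S}\newcommand{\fI}{\mathfrak I}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}\newcommand{\e}{\mathrm e}\renewcommand{\d}{\,\mathrm d}
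\newcommand{\ve}{\varepsilon}\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\n}{N}\DeclareMathOperator{\nm}{Nm}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cost}{cost}\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Weak approximation on cubic hypersurfaces]{Weak approximation on cubic hypersurfaces in nine or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any number field, the Hasse principle and weak approximation are shown to hold on the smooth locus of every geometrically integral, non-conical cubic hypersurface of dimension at least $7$. No condition is placed on the singularities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The sharpest forms of the circle method rely on square-root cancellation in complete exponential sums, and this can fail on a singular hypersurface. If one only wants a single rational point, one may assume that there is none and use this assumption to restrict the singularities. That device says nothing about the distribution of rational points on a hypersurface which has some. In this paper we treat the distribution problem for cubic hypersurfaces with arbitrary singularities. We write $X_\sm$ for the smooth locus of $X$.

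\begin{theorem}\label{t:main}
Let $K$ be a number field and let $X\subset\PP_K^{n-1}$ be a geometrically integral cubic hypersurface which is not a cone. If $n\geq9$ then $X_\sm(K)$ is dense in $\prod_vX_\sm(K_v)$.
\end{theorem}

Cones have to be excluded, since there are cubic surfaces which fail weak approximation \cite{SD}. The product is non-empty when $n\geq10$, by Lewis \cite{Lewis}, and we obtain the following consequence.

\begin{corollary}\label{c:main}
Let $X\subset\PP_K^{n-1}$ be any cubic hypersurface over a number field $K$. If $n\geq10$ then $X(K)\neq\emptyset$. If $n=9$ then $X$ satisfies the Hasse principle.
\end{corollary}

The best previous bound in Theorem \ref{t:main} was $n\geq19$, due to Swarbrick Jones \cite{SJ}. More was known about the existence of points. For non-singular $X$ over $\QQ$, Heath-Brown \cite{HB83} treated $n\geq10$ and Hooley \cite{Hoo88} treated $n=9$. Browning and Vishe \cite{BV} proved that $X(K)\neq\emptyset$ for non-singular $X$ and $n\geq10$ over any number field, improving on Skinner \cite{Sk}. For arbitrary $X$, Pleasants \cite{Pl} needs $n\geq16$ over a general number field, and $n\geq14$ suffices over $\QQ$ \cite{HB07} and over imaginary quadratic fields \cite{BH}. Recently Bonolis, Browning, Glas and Wang \cite{BBGW} proved that $X(\QQ)\neq\emptyset$ whenever $n\geq10$.

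Theorem \ref{t:main} therefore strengthens the main theorem of \cite{BV} in its hypothesis, its range and its conclusion. It does not reach the range $n\geq5$ expected for non-singular $X$ \cite[Appendix A]{PV}. Our estimates have only a logarithm to spare at $n=9$, and we have nothing new to say about $n\leq8$.

As in \cite{SJ}, the proof divides according to the rational linear spaces on $X$. If $X$ contains a $K$-line we use the fibration method of Harari \cite{Har}, together with a computation of the divisor class group (\S\ref{s:lines}). If $X$ has no $K$-line and no singular $K$-point, we reduce to $n=9$ and prove an asymptotic formula, Theorem \ref{t:asymp}.

The second case owes its plan to \cite{BBGW}. In particular, the following ideas appear there: bounding the rank strata of the Hessian by Kempf's theorem (Lemma \ref{l:rank} is a variant of their incidence bound); stratifying exponential sums by Gysin maps and projective duality; a stratified geometric sieve; majorants for cube-full sums which depend only on a cube root of the modulus; and localisation at the bad primes. We have to carry this out in nine variables, and without assuming that $X(K)$ is empty. At $n=9$ Hooley gains a power of a logarithm from the mean absolute value of the exponential sums, which requires information on monodromy. We use instead a bilinear argument of the kind introduced by Daboussi and K\'atai \cite{Kat}. Our $\delta$-function is a variant of those in \cite{DFI,HB96,BV}, with a two-variable kernel as in Getz \cite{Getz}.

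\section{Technical preliminaries}

Let $K$ have degree $d$, ring of integers $\fo$, different $\fd$ and absolute discriminant $D_K$. We fix an embedding $\overline K\subset\CC$. Put $V=K\otimes\RR=\prod_{v\mid\infty}K_v$ and $d_v=[K_v:\RR]$. We give $V$ the measure which is self-dual for $\e(t)=e^{2\pi i\operatorname{Tr}t}$, so that $\fo$ has covolume $D_K^{1/2}$. For $t\in V$ let
\[
|t|=\max_v|t_v|,\qquad \cH(t)=\prod_{v\mid\infty}\max\{1,|t_v|\}^{d_v}.
\]
The function $\cH^{-a}$ is integrable when $a>1$. For a prime ideal $\fp$ we write $p=\n\fp$, let $\pi$ be a uniformiser, and give $\fo_\fp$ measure $1$. The notation $\n\fq\sim R$ means $R\leq\n\fq<2R$. Implied constants may depend on $K$, on the cubic form, on the weights chosen in \S\ref{s:delta}, and on the parameters $\ve,\eta,A$.

A \emph{box of size $B$} in $V^m$ is a translate of $\{x:|x_{i,v}|\leq B_v\text{ for all }i,v\}$, where $\prod_vB_v^{d_v}=B$. Two distinct elements of a residue class modulo $\fm$ differ by an element of norm at least $\n\fm$. On subdividing, we see that a box of size $B$ in $V$, of any shape, contains
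\begin{equation}\label{e:box}
O(1+B/\n\fm)
\end{equation}
elements of each class modulo $\fm$.

Let $X$ be defined by $F\in\fo[x_1,\dots,x_n]$. We write $\hat X\subset\AA^n$ for the affine cone $F=0$ and $\Sigma$ for its singular cone $\nabla F=0$. Dimensions of cones are always affine dimensions. Let $M(x)$ be the Hessian matrix, let $\kappa(x)=\dim\ker M(x)$, and let $\Phi(x,y,z)=y^TM(x)z$. This is a symmetric trilinear form, with $\Phi(x,x,\cdot)=2\nabla F(x)$.

\begin{lemma}\label{l:tangent}
Let $z\mapsto A_0+A(z)$ be a family of symmetric matrices over an algebraically closed field, with $A$ linear. Suppose that the rank is constant on a reduced variety $W$. If $z\in W$ and $t\in T_zW$, then the bilinear form $A(t)$ vanishes on $\ker(A_0+A(z))$.
\end{lemma}

\begin{proof}
Choose a basis in which $A_0+A(z)$ consists of an invertible block bordered by zeros. The minors obtained by adding one row and one column to this block vanish on $W$. Their derivatives along $t$ are non-zero multiples of the entries in question.
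\end{proof}

\begin{lemma}\label{l:codim2}
Let $G$ be a cubic form over $K$ in $j\geq3$ variables. If its singular cone has codimension at most $1$ in $\AA^j$, then that cone is a $K$-subspace. If the codimension is $2$, then $G$ vanishes on a $K$-subspace of dimension $j-3$. If moreover $G$ is absolutely irreducible, then it is singular along a $K$-subspace of codimension $2$.
\end{lemma}

\begin{proof}
In the first case $G$ is zero or has a repeated linear factor. If $G$ is reducible over $\overline K$, the common zeros of its linear factors form a $K$-subspace of codimension at most $3$. If $G$ is absolutely irreducible, a general plane section has at most one singular point. The codimension $2$ part of the singular cone then has degree $1$.
\end{proof}

We call $X$ \emph{determinantal} if $n=9$ and $F$ is equivalent over $\overline K$ to the generic $3\times3$ determinant.

\begin{lemma}\label{l:det}
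If $X$ is determinantal and $X_\sm(K_v)\neq\emptyset$ for all $v$, then $X$ contains a $\PP^3$ defined over $K$.
\end{lemma}

\begin{proof}
The dual variety $X^*$ is a form of the Segre variety $\PP^2\times\PP^2$. It is therefore the Weil restriction of a Severi--Brauer surface over a quadratic \'etale $K$-algebra, and so it satisfies the Hasse principle. The Gauss map gives it points everywhere locally, whence it has a $K$-point. At a matrix of rank one, the annihilator of the tangent space to the cone over $X^*$ is a $4$-dimensional space of singular matrices.
\end{proof}

\section{Cubic hypersurfaces containing a line}\label{s:lines}

Say that a smooth projective variety has property (BM) if its $K$-points are dense in its Brauer--Manin set. We use two known results.

\begin{itemize}
\item[(F1)] A conic bundle surface over $\PP^1_K$ with at most five singular geometric fibres has (BM). This is due to Colliot-Th\'el\`ene, Sansuc, Swinnerton-Dyer, Salberger and Skorobogatov \cite{CTSSD,CT90,SS}; see the introduction of \cite{BMS} for a summary.
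\item[(F2)] Let $Y\to\PP^m_K$ be a dominant morphism, with $Y$ smooth and projective, whose generic fibre is a geometrically rational surface with a rational point. If the fibres over the $K$-points of a dense open set have (BM), then so does $Y$. This is a case of Harari's theorem \cite[Th\'eor\`eme 4.3.1]{Har}.
\end{itemize}

\begin{lemma}\label{l:lines}
Theorem \ref{t:main} holds if $X$ has a singular $K$-point or contains a $K$-line.
\end{lemma}

\begin{proof}
A singular $K$-point is a double point, since $X$ is not a cone, and projection from it shows that $X$ is $K$-rational. We may therefore suppose that $X$ has no singular $K$-point and contains a $K$-line. In particular $X_\sm(K)\neq\emptyset$.

\emph{Quadric bundles.} Let $\Pi\subset X$ be a linear $K$-space of dimension $r\geq1$. Projection from $\Pi$ defines a morphism $\mathrm{Bl}_\Pi X\to\PP^{n-r-2}$, whose fibres are the residual quadrics in $\PP^{r+1}$. The blow-up is smooth above $X_\sm$. By generic smoothness, any singular point of a general fibre lies above a singular point of $X$. A singular quadric over $K$ has a singular $K$-point, so the general fibre is smooth.

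Suppose that $r\geq3$. Take local points on smooth fibres at a finite set of places, including the real ones, and approximate their images by a $K$-point of the base. The fibre over that point is a smooth quadric in at least five variables, so it has points everywhere locally. It satisfies the Hasse principle and weak approximation, and the theorem follows. From now on we may assume that $X$ contains no $\PP^3$ over $K$. By Lemma \ref{l:det}, $X$ is not determinantal.

\emph{Property} (BM). Take $\Pi$ to be a line and let $x\in\Pi(K)$. The discriminant of the residual conic is a non-zero quintic form on $\PP^{n-3}$. Choose a $K$-plane $\Pi_0\supset\Pi$ at which it does not vanish and which is not tangent to $X$ at $x$. The fibres of projection from $\Pi_0$ are cubic surfaces which are smooth at $x$. The general one is birational to the restriction of our conic bundle to a line, so it is a conic bundle with at most five singular fibres. By (F1) and (F2), a smooth projective model $\widetilde X$ of $X$ has (BM). It remains to prove that $\Br\widetilde X=\Br K$. For smooth $X$ this is in \cite[Appendix A]{PV}, so we assume that $X$ is singular.

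\emph{Linear divisors.} We claim that $X_{\overline K}$ contains no linear space of codimension $2$ in $\PP^{n-1}$. Consider all $2$-dimensional spaces $E$ of linear forms with $F\in(E)$. If two of them had $E\cap E'=0$, then $F$ would lie in $(E)\cap(E')=(E)(E')$. It would then involve at most eight linear forms, and $X$ would be a cone. So any two of the spaces meet. It follows that they all lie in a $3$-dimensional space, or all contain one form $w$. In the latter case each $E$ gives a linear factor of $F$ modulo $w$, so there are at most three of them. In either case their span has dimension at most $4$. It is defined over $K$, so if there were any such $E$ then $X$ would contain a $\PP^{n-5}$ over $K$. This proves the claim. By Lemma \ref{l:codim2}, $X$ is normal.

\emph{The class group.} Let $D$ be a prime divisor of degree at most $3$ on $X_{\overline K}$. If $D$ spans $\PP^{n-1}$, it is a variety of minimal degree and codimension $2$. Its ideal is then generated by the $2\times2$ minors of a $2\times3$ matrix of linear forms \cite{EH}, so that $F$ is a $3\times3$ determinant of linear forms. As $X$ is not a cone and $n\geq9$, this makes $X$ determinantal, which has been excluded. Hence $D$ lies in a hyperplane, and by the claim it is a full hyperplane section, of degree $3$.

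Over $\overline K$, move a singular point to $(1,0,\dots,0)$ and write $F=x_1Q+G$, with $Q,G$ forms in $x_2,\dots,x_n$. The open set $Q\neq0$ in $X$ is isomorphic to the open set $Q\neq0$ in $\PP^{n-2}$. So the class group of $X_{\overline K}$ is generated by the hyperplane class and the components of the divisor of $Q$. This divisor has degree $6$. By the last paragraph it is either prime or a sum of two hyperplane sections. Thus $\Pic(X_{\sm,\overline K})=\ZZ$, with trivial Galois action.

Since $X_{\overline K}$ is rational, every class in $\Br\widetilde X$ vanishes over $\overline K$. Since $X$ is normal, the only units on $X_{\sm,\overline K}$ are constants. The Hochschild--Serre spectral sequence for $X_\sm$ now embeds $\Br\widetilde X/\Br K$ in $H^1(K,\ZZ)=0$.
\end{proof}

\section{Cubic hypersurfaces without lines}\label{s:geometry}

Throughout this section we make the hypothesis
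\begin{equation}\tag{H}\label{H}
X\text{ has no singular $K$-point and contains no $K$-line.}
\end{equation}

\subsection{The Hessian}

We use the following theorem of Kempf \cite[Theorem 4.2 and Corollary 4.3]{Kem}. Let a reductive group over a perfect field $k$ act on an affine $k$-variety. If the closure of the orbit of a $k$-point $x$ meets a closed invariant $k$-subvariety $Z$, then there is a one-parameter subgroup $\lambda$ over $k$ with $\lim_{s\to0}\lambda(s)x\in Z$.

\begin{lemma}\label{l:weights}
Let $e_1,\dots,e_n$ be a basis of $\CC^n$ and let $w_1,\dots,w_n$ be integers such that $\Phi(e_i,e_j,e_k)=0$ whenever $w_i+w_j+w_k<0$. Then $\sum w_i\geq0$. If equality holds, $F$ is linearly equivalent to the sum of its monomials of weight zero.
\end{lemma}

\begin{proof}
We first show that the $\mathrm{SL}_n$-orbit of $F$ is closed. Otherwise Kempf's theorem, applied to the boundary of the orbit, gives a basis of $K^n$ and weights $w_1\leq\dots\leq w_n$ with the stated property, having sum zero and $w_1<0$. If $w_2<0$, then $e_1,e_2$ span a $K$-line on $X$. So $w_2\geq0$. Now $e_1$ is a $K$-point of $X$, hence non-singular, so some $w_i$ is at least $-2w_1$. The sum is then positive, which is a contradiction.

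For the given weights, if $\sum w_i<0$ then the weights $nw_i-\sum_jw_j$ drive $F$ to $0$. If $\sum w_i=0$ then the $w_i$ drive $F$ to its part of weight zero. Both assertions follow, since the orbit is closed.
\end{proof}

\begin{lemma}\label{l:rank}
{\rm(i)} If $T,N\subset\CC^n$ are subspaces with $\Phi(T,N,N)=0$, then $3(\dim T+\dim N)\leq4n$.

{\rm(ii)} If $x$ is a general point of an irreducible cone $0\neq W\subset\hat X$, then $3(\dim W+\kappa(x))\leq4n-3$.

{\rm(iii)} If moreover $W\subset\Sigma$, then $\kappa(x)\geq\dim W$ and $3(\dim W+\kappa(x))\leq4n-6$. In particular $3\dim\Sigma\leq2n-3$.
\end{lemma}

\begin{proof}
Put $I=T\cap N$ and $J=T+N$, so that $\Phi(I,I,J)=0$. Take a basis adapted to $I\subset J$. Give weight $-2$ to the vectors in $I$, weight $1$ to the other vectors in $J$, and weight $4$ to the rest. Lemma \ref{l:weights} applies, and the weights have sum $4n-3(\dim T+\dim N)$. This gives (i).

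For (ii) and (iii) take $T=T_xW$ and $N=\ker M(x)$, as Lemma \ref{l:tangent} allows. We have $x\in T$ and $\Phi(x,N,\cdot)=0$, and we include $x$ in the basis. If $x\notin\Sigma$, then $x\in J\setminus I$ and $\Phi(x,x,J)=0$. We may therefore lower the weight of $x$ from $1$ to $-2$. If $W\subset\Sigma$, then $T\subset N$, so that $x\in I$ and $\Phi(x,J,\cdot)=0$. We may then lower the weight of $x$ from $-2$ to $-8$.
\end{proof}

From here until \S\ref{s:end} we assume that $n=9$, that \eqref{H} holds, and that $X_\sm(K_v)\neq\emptyset$ for all $v$.

\begin{lemma}\label{l:sigma}
We have $\dim\Sigma\leq4$.
\end{lemma}

\begin{proof}
Otherwise equality holds in Lemma \ref{l:rank}(iii), with $T=N$ of dimension $5$. Let $x_0;t_1,\dots,t_4;y_1,\dots,y_4$ be the coordinates of weights $-8,-2,4$. By Lemma \ref{l:weights}, $F$ is equivalent to its part of weight zero,
\[
F_0=x_0Q(y)+\sum y_iq_i(t).
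\]
Here $Q$ and the $q_i$ are quadratic, and $Q$ is non-degenerate because $M(x)$ has rank $4$. We may arrange the $y_i$ and $q_i$ as $2\times2$ matrices, with $Q=\det y$.

The degeneration from $F$ to $F_0$ fixes the line through $x$. By semicontinuity, the singular cone of $F_0$ has dimension at least $5$ at $x$. Near $x$, the equations $\nabla_yF_0=0$ say that the cofactor matrix of $y$ is $-q(t)/x_0$. They define a smooth variety of dimension $5$, on which $\partial F_0/\partial x_0=\det y$ must therefore vanish. Hence $\det q(t)=0$ identically, and $q_{ij}=a_ib_j$ for suitable forms $a_i,b_j$.

If the $a_i$ or the $b_j$ are constants, then $F_0$ vanishes on a subspace of dimension $7$, contrary to Lemma \ref{l:rank}(i). So they are linear forms, and they are independent since $X$ is not a cone. Thus $F_0=x_0\det y+a^Tyb$ is the generic determinant. Lemma \ref{l:det} now contradicts \eqref{H}.
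\end{proof}

\subsection{Hyperplane sections}

For $c\neq0$ let $X_c$ be the section of $X$ by $c\cdot x=0$. Let $G_c$ be the set of $x\in\hat X$ such that $\nabla F(x)$ is a non-zero multiple of $c$. Fix a prime $\ell$. The class of the Cartier divisor $X_c$ defines Gysin maps on geometric $\ell$-adic cohomology,
\[
g_c^i:H^{i-2}(X_c)(-1)\longrightarrow H^i(X).
\]
For $1\leq e\leq5$, let $Z_e\subset\AA_K^9$ be the Zariski closure of the set consisting of $0$ and of those $c$ for which
\begin{equation}\label{e:Z}
g_c^i\text{ is not bijective for some }i\geq8+e,\quad\text{or}\quad\dim G_c\geq\max\{e,2\}.
\end{equation}
Let $Z_{1/2}$ be the union of $Z_1$ and the closure of $\{c:G_c\neq\emptyset\}$, and put $Z_0=\AA^9$. These cones decrease as $e$ increases. We define $j_e$ by
\[
\begin{array}{c|cccccc}
e&1/2&1&2&3&4&5\\\hline
j_e&1&1&2&3&5&6.
\end{array}
\]

\begin{lemma}\label{l:strata}
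{\rm(i)} For every $c\neq0$ we have $\dim G_c\leq5$, and $g_c^i$ is bijective for $i\geq14$.

{\rm(ii)} For $e>0$ we have $\codim Z_e\geq j_e$.

{\rm(iii)} For $e>0$, the Zariski closure of $Z_e(K)$ has codimension greater than $3\lfloor e\rfloor/2$.

{\rm(iv)} A general point of $\hat X$ has $\kappa(x)\leq2$.
\end{lemma}

\begin{proof}
Choose an algebraic Whitney stratification of $X(\CC)$ with $X_\sm$ as its open stratum. Let $\Lambda$ be the set of $(x,c)$, with $x\neq0$ in the cone over a stratum, such that $c$ annihilates the tangent space to that cone at $x$. It is closed in $(\CC^9\setminus0)\times\CC^9$, by Whitney's condition (a). Let $\Lambda_c$ be its fibre over $c\neq0$, with $\dim\emptyset=0$. Then $G_c\subset\Lambda_c$. On $\Lambda_c$ we have $c\cdot x=0$ and $\nabla F(x)=Q_c(x)c$, for a quadratic form $Q_c$. Since $Q_c=0$ cuts $\Lambda_c$ down into $\Sigma$, we have $\dim\Lambda_c\leq5$.

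\emph{The Gysin map.} We claim that $g_c^i$ is bijective for $i\geq9+\dim\Lambda_c$. We may use Betti cohomology with rational coefficients. Let $\iota:X_c\to X$ and $\jmath:X\setminus X_c\to X$ be the inclusions. Let $\mathcal K$ be the cone of the map $\QQ_{X_c}[-2]\to\iota^!\QQ_X$ given by the divisor class.

Away from $\PP(\Lambda_c)$ the hyperplane is transverse to the strata. By Thom's isotopy lemma \cite{GM}, $X$ is then locally a product of $X_c$ and a disc. So $\mathcal K$ is supported on $\PP(\Lambda_c)$. As $\jmath$ is affine, both $\QQ_X$ and $R\jmath_*\QQ$ lie in ${}^pD^{\leq7}$, whence $\mathcal K\in{}^pD^{\leq8}$. It follows that $H^i(\mathcal K)=0$ for $i>7+\dim\Lambda_c$; see \cite[\S\S4.1--4.2]{BBD}. Moreover $H^i(X\setminus X_c)=0$ for $i>7$, since $X\setminus X_c$ is affine. The two long exact sequences prove the claim.

This proves (i). It also shows that $Z_e\setminus0$ lies in the set where $\dim\Lambda_c\geq\lceil e\rceil$, which is closed in $\CC^9\setminus0$.

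\emph{Duality.} Let $Y\neq0$ be an irreducible cone of codimension $j$. For a smooth point $c$ of $Y$ put $L_c=(T_cY)^\perp$, a subspace of $c^\perp$ of dimension $j$. We claim that
\begin{equation}\label{e:dual}
\Lambda_c\subset L_c\quad\text{for general }c\in Y.
\end{equation}
On the conormal bundle of the cone over a stratum, both $c\cdot x$ and $c\cdot\mathrm dx$ vanish, and hence so does $x\cdot\mathrm dc$. Consider a component of $\Lambda\cap(\CC^9\times Y)$ which dominates $Y$. An open part of it lies in one such bundle, and at a general point its tangent space maps onto $T_cY$. So $x\in L_c$ at a general point, and \eqref{e:dual} follows by continuity.

Suppose now that $\dim\Lambda_c\geq e$ on $Y$, where $e\geq1$ is an integer. Then $j\geq e$. If $j=e$, then $\Lambda_c=L_c\setminus0$ for general $c$, and so $\Phi(L_c,L_c,c^\perp)=0$. Lemma \ref{l:rank}(i), with $T=c^\perp$, rules out $j=e=5$.

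Suppose that $j=e=4$. If $Q_c$ had rank at most $1$ on $L_c$, there would be a $3$-dimensional $I\subset L_c$ with $\Phi(I,L_c,\cdot)=0$. Give weight $-2$ to $I$, weight $0$ to one more vector of $L_c$, and weight $1$ to the remaining five vectors. This contradicts Lemma \ref{l:weights}, so the rank is at least $2$. The pairs $(x,c)$ with $x\in L_c$ and $Q_c(x)\neq0$ form a variety of dimension $9$, on which $x$ determines $c$ up to a scalar. These $x$ are therefore dense in $\hat X$. For each of them, the set of $y\in L_c$ with $Q_c(y)=Q_c(x-y)=0$ is non-empty, because the isotropic vectors span $L_c$. It thus has dimension at least $2$. Both $y$ and $x-y$ lie in $\Sigma$, so the addition map on $\Sigma\times\Sigma$ gives $2\dim\Sigma\geq8+2$. This contradicts Lemma \ref{l:sigma}, and (ii) follows.

By Lemma \ref{l:rank}(ii), a general point of $\hat X$ has $\kappa(x)\leq3$. If $\kappa(x)=3$, then $\nabla F$ maps $\hat X$ to a cone of dimension $5$, with $\dim G_c=4$ at a general point. We have just excluded this, which proves (iv).

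\emph{Rational points.} Part (iii) follows from (ii) when $e=1/2$. Let $e\geq1$ and let $Y$ be a component of the closure of $Z_e(K)$, of codimension $j\leq3e/2$. Then $j\leq7$. For a general $c\in Y(K)$, the space $L_c$ is defined over $K$. By \eqref{e:dual}, the form $F|_{L_c}$ has a singular cone of dimension at least $e$.

If $j\geq2$ then $e\geq2$. The singular cone has codimension at most $j/3$ in $L_c$, which is at most $1$ if $j\leq5$ and at most $2$ otherwise. So $X$ contains a $K$-line. This is clear when $j=2$ and follows from Lemma \ref{l:codim2} when $j\geq3$. It contradicts \eqref{H}.

There remains $j=e=1$, when $Y$ is a component of $Z_1$. Here $\PP(\Lambda_c)=\PP(L_c)$ is a single $K$-point, which is non-singular by \eqref{H}. Thus $Y$ is the cone over the dual variety of $X$, and the Gauss map is generically finite, hence generically unramified. For general $c\in Y$, therefore, $\PP(\Lambda_c)$ is one smooth point of $X$, at which $X_c$ has an ordinary double point. The link of this $6$-dimensional singularity is the unit tangent bundle of $S^6$, which is a rational homology sphere. So $X_c$ is a rational homology manifold near the point, and $\mathcal K=0$. Hence $g_c^i$ is bijective for $i\geq9$, while $\dim G_c=1$. A general point of $Y$ thus fails \eqref{e:Z} with $e=1$, contradicting the definition of $Z_1$.
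\end{proof}

\section{The smooth $\delta$-function and its application}\label{s:delta}

For a non-zero ideal $\fq$ let $r_\fq(m)$ be the Ramanujan sum, that is, the sum of the primitive additive characters modulo $\fq$ at $m\in\fo$. Let $\delta(m)$ be $1$ if $m=0$ and $0$ otherwise.

\begin{lemma}\label{l:delta}
For large $Q$ there are continuous functions $p_\fq$ on $V$, vanishing unless $\n\fq\ll Q^d$, and a constant $c_Q$ tending to $D_K^{1/2}$ as $Q\to\infty$, such that
\[
\delta(m)=\frac{c_Q}{Q^{2d}}\sum_\fq r_\fq(m)\int_Vp_\fq(t)\e(tm/Q^2)\d t\qquad(m\in\fo).
\]
With $\rho=\n\fq\,\cH(t)/Q^d$, we have $p_\fq(t)\ll(1+\rho)^{-A}$ for every $A>0$, and $p_\fq(t)=1+O(\rho)$.
\end{lemma}

\begin{proof}
Take $\omega,U\in C_c^\infty(V)$ with $\omega(0)=0$, $\int\omega=1$ and $U(0)=1$. Put
\[
h(x,y)=\omega(x)U(y)-U(x)\omega(y),\qquad g(x,s)=\int_Vh(x,y)\e(-sy)\d y.
\]
Since $h$ is antisymmetric, the involution $q\mapsto m/q$ gives
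\[
\sum_{0\neq q\in\fo,\ q\mid m}h\Big(\frac qQ,\frac m{qQ}\Big)=\delta(m)\sum_{q\in\fo}\omega(q/Q).
\]
The last sum is asymptotic to $D_K^{-1/2}Q^d$. Detect the condition $q\mid m$ by $|\nm q|^{-1}\sum_{\fq\mid(q)}r_\fq(m)$, apply Fourier inversion in $y$, and substitute $s=tq/Q$. We obtain the formula, with
\[
p_\fq(t)=\sum_{0\neq q\in\fq}g(q/Q,tq/Q).
\]

Define $T\in V$ by $T_v=\max\{1,|t_v|\}$. The functions $f(x)=g(x/T,tx/T)$ lie in a bounded subset of the Schwartz space. We have $f(0)=-1$. We also have $\int f=0$, because $\iint h(x,y)\e(-txy)\d x\d y=0$ by antisymmetry. Now $p_\fq(t)$ is the sum of $f$ over the non-zero vectors of the lattice $TQ^{-1}\fq$. These have norm at least $\rho$ and hence length $\gg\rho^{1/d}$, which settles the case $\rho\geq1$. The lattice has covolume $\asymp\rho$, and the non-zero vectors of its dual have length $\gg\rho^{-1/d}$. For $\rho\leq1$, Poisson summation therefore gives $p_\fq(t)=-f(0)+O(\rho)$.
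\end{proof}

Let $\cS$ be a finite set of primes which generates the class group and contains all primes dividing $6\ell\fd$. We require it to contain all primes whose norm is below a suitable constant depending on $F$.

Call $x\in\hat X(K_v)$ \emph{regular} if $\nabla F(x)\neq0$ and $\kappa(x)\leq2$. By Lemma \ref{l:strata}(iv), the regular points are dense in $X_\sm(K_v)$. For each $v\mid\infty$ choose a regular point $x_v$, and a smooth $W_v\geq0$ which is positive at $x_v$ and supported in a sufficiently small ball about it. Put $W=\prod_vW_v$. For $\fp\in\cS$ choose a regular point $x_\fp\in\fo_\fp^9$ and put
\[
\Omega_\fp=\fo_\fp^\times(x_\fp+\fp^l\fo_\fp^9).
\]
Here $l$ is so large that $\nabla F\neq0$ on $\Omega_\fp$, and that some $7\times7$ minor of $M$ has constant non-zero absolute value there. For $\fp\notin\cS$ put $\Omega_\fp=\fo_\fp^9$. Let $N(P)$ be the sum of $W(x/P)$ over the zeros $x\in\fo^9$ of $F$ which lie in every $\Omega_\fp$.

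\begin{theorem}\label{t:asymp}
Suppose that $n=9$, that \eqref{H} holds, and that $X_\sm(K_v)\neq\emptyset$ for all $v$. Then
\[
N(P)=(D_K^{-4}\fS\fI+o(1))P^{6d}
\]
as $P\to\infty$, where the singular series $\fS$ and the singular integral $\fI$ are positive.
\end{theorem}

We take $Q=P^{3/2}$. For each ideal class fix an ideal $\fa=\fd\prod_{\fp\in\cS}\fp^{b_\fp}$ in the inverse class, with all $b_\fp\geq l$, and put $b_\fp=0$ for $\fp\notin\cS$. For $\fq$ in the given class choose a generator $q$ of $\fa\fq$. After multiplying by a unit we may assume that $|q_v|\asymp(\n\fq)^{1/d}$ for all $v\mid\infty$. Let $\chi$ be an additive character of $K_\fp$ with conductor $\fo_\fp$, and define
\[
S_\fp(k,c)=\int_{\Omega_\fp}r_{\fp^k}(F(x))\chi\big(\pi^{-k-b_\fp}c\cdot x\big)\d x,\qquad
S_\fq(c)=\prod_\fp S_\fp(\operatorname{ord}_\fp\fq,c).
\]
The local factor is unchanged when $c$ is multiplied by a unit. It vanishes unless $c\in\fo_\fp^9$, and is then at most $p^k$ in modulus. For $c\in\fo^9$, the product $S_\fq(c)$ depends only on $c$ modulo $\fa\fq$. Put
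\[
I(t,\xi)=\int_{V^9}W(x)\e(tF(x)-\xi\cdot x)\d x.
\]
Insert Lemma \ref{l:delta} into $N(P)$ and apply Poisson summation for $K^9$ in its adeles. The frequencies which occur are $c/q$ with $c\in\fo^9$, and we obtain
\begin{equation}\label{e:poisson}
\frac{N(P)}{P^{6d}}=\frac{c_Q}{D_K^{9/2}}\sum_\fq\int_Vp_\fq(t)\sum_{c\in\fo^9}S_\fq(c)I(t,Pc/q)\d t.
\end{equation}

\section{Cubic exponential integrals}

\begin{lemma}\label{l:I}
Put $T_v=\max\{1,|t_v|\}$. For every $A>0$ we have
\[
I(t,\xi)\ll\cH(t)^{-7/6}\int_{|x|\ll1}\prod_{v\mid\infty}\bigg(1+\frac{|\xi_v-t_v\nabla F(x_v)|}{T_v^{2/3}}\bigg)^{-A}\d x.
\]
\end{lemma}

\begin{proof}
The integral factorises, so we work at one place and omit it from the notation. Let $h=T^{-1/3}$, and take a smooth $\phi$ with small support and integral $1$. By translation invariance,
\[
I(t,\xi)=\iint W(x+hy)\phi(y)\e\big(tF(x+hy)-\xi\cdot(x+hy)\big)\d y\d x.
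\]
Up to a factor of modulus $1$, the inner integral is
\[
\int\psi(y)\e\big(\tfrac12th^2y^TM(x)y+\beta\cdot y\big)\d y,
\]
where $\beta=h(t\nabla F(x)-\xi)$ and $\psi(y)=W(x+hy)\phi(y)\e(th^3F(y))$. The function $\psi$ has bounded support and bounded derivatives. It vanishes unless $x$ is close to the chosen regular point.

If $|t|\geq1$, the quadratic phase has at least $7d_v$ real eigenvalues of order $T^{1/3}$. Parseval's identity in the corresponding variables, together with the Fresnel integral, bounds the inner integral by $O(T^{-7d_v/6})$. The same bound is trivial if $|t|<1$. When $|\beta|$ exceeds a large multiple of $T^{1/3}$, the gradient of the phase has order $|\beta|$ and its second derivatives are $O(T^{1/3})$. Integration by parts then gives $O(|\beta|^{-A'})$ for every $A'$. Together these bounds prove the lemma.
\end{proof}

\section{Cubic exponential sums}

In this section $\fa$ is fixed, and we use the corresponding definition of $S_\fq(c)$ for all $\fq$.

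\subsection{Cube-free moduli}

The Gysin maps are the stalks of a morphism of constructible sheaves on $\AA^9\setminus0$ over $\fo[1/\ell]$. The condition \eqref{e:Z} is therefore constructible over $\fo[1/\ell]$, and the Betti numbers of the $X_c$ are bounded. Extend each $Z_e$ over $\fo$ by taking its closure. By Chevalley's theorem and our choice of $\cS$, the following remain valid over $\overline{\FF}_\fp$ for $\fp\notin\cS$: the defining properties of the $Z_e$; Lemma \ref{l:strata}(i); Lemma \ref{l:rank}(i); and our dimension bounds for $\Sigma$, for the $Z_e$ and for the rank strata of $M$. For such $\fp$, let $e_\fp(c)$ be the largest $e$ with $c\bmod\fp\in Z_e$.

\begin{lemma}\label{l:free}
Let $\fp\notin\cS$ and $e=e_\fp(c)$. Then
\[
S_\fp(1,c)\ll p^{-4+\lfloor e\rfloor/2},\qquad S_\fp(2,c)\ll p^{-8+\lceil e\rceil}.
\]
Moreover $S_\fp(2,c)=0$ if $e=0$.
\end{lemma}

\begin{proof}
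If $c\not\equiv0\bmod\fp$, then
\[
S_\fp(1,c)=p^{-8}\big(1+p\#X_c(\FF_\fp)-\#X(\FF_\fp)\big).
\]
In the trace formula for $p\#X_c-\#X$, the terms of degree $i\geq9+\lfloor e\rfloor$ cancel, since $g_c^i$ is bijective. The other terms are $O(p^{4+\lfloor e\rfloor/2})$, by Deligne \cite{Del}.

If $c\equiv0$, then $e=5$ and $S_\fp(1,c)=p^{-8}(p-1)(\#X-\#\PP^7)$. A hypersurface of dimension $7$ whose singular locus has dimension at most $3$ has $\#\PP^7+O(p^{11/2})$ points, by Hooley \cite{Hoo91}. This gives the first bound.

For the second, write $r_{\fp^2}(m)=\sum_a\chi(am/\pi^2)$, the sum being over units modulo $\fp^2$. Averaging over shifts of $a$ and of $x$ by multiples of $\pi$, we find that
\[
|S_\fp(2,c)|\leq p^{-8}\#\{(a,x)\in\FF_\fp^\times\times\hat X(\FF_\fp):a\nabla F(x)+c=0\}.
\]
The cardinality is $\#G_c(\FF_\fp)$ if $c\not\equiv0$, and is $O(p^5)$ if $c\equiv0$.
\end{proof}

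\subsection{Higher powers and bad primes}

For $k\geq0$ put $u=\lfloor k/3\rfloor$ and $u'=\lceil k/3\rceil$. A \emph{cell} of level $k$ is a coset $\mathcal A\subset\fo_\fp^9$ of an $\fo_\fp$-lattice $\Gamma$ with $\fp^{u'}\fo_\fp^9\subset\Gamma\subset\fp^u\fo_\fp^9$. We define
\[
\cost(\mathcal A)=[\Gamma:\fp^{u'}\fo_\fp^9]^{k/3-u}.
\]
Take any basis of $\fo_\fp^9$ and put $\Gamma$ in triangular form. If $c\in\mathcal A$ and $c_1,\dots,c_{i-1}$ are given, then $c_i$ lies in one class modulo $\fp^{m_i}$, where $m_i\in\{u,u'\}$ and
\begin{equation}\label{e:cost}
\prod_{i=1}^9\max\{1,p^{k/3-m_i}\}=\cost(\mathcal A).
\end{equation}
In particular $\mathcal A$ has measure at most $p^{-3k}\cost(\mathcal A)$.

\begin{lemma}\label{l:full}
Suppose that $\fp\in\cS$ or $k\geq3$. There are weights $w_{\mathcal A}\geq0$, indexed by the cells of level $k$, such that $|S_\fp(k,\cdot)|\leq\sum w_{\mathcal A}1_{\mathcal A}$, and such that $\mu_\fp(k)=\sum w_{\mathcal A}\cost(\mathcal A)$ satisfies
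\[
\mu_\fp(k)\ll p^{-k/6}\quad(\fp\in\cS),\qquad\mu_\fp(k)\leq p^{-1-k/100}\quad(\fp\notin\cS).
\]
\end{lemma}

\begin{proof}
For $\fp\in\cS$ and bounded $k$ there is nothing to prove. So let $k\geq3$, with $u'\geq l$ if $\fp\in\cS$. Put $m=k-2u'$, so that $0\leq m\leq u$. Let $\nu(x)$ be the order of the kernel of $M(x)$ modulo $\fp^m$.

The Ramanujan sum $r_{\fp^k}(F(x))$ vanishes unless $\fp^u\mid F(x)$. Insert this condition, expand the Ramanujan sum, and average over the shifts $x+\pi^{u'}y$. The cubic term in $y$ disappears, and what remains is a quadratic Gauss sum modulo $\fp^m$. This vanishes unless $a\nabla F(x)+\pi^{-b_\fp}c\equiv0\bmod\fp^{u'}$, and its normalised modulus is at most $(\nu(x)p^{-9m})^{1/2}$. Hence
\begin{equation}\label{e:gauss}
|S_\fp(k,c)|\leq p^{-9m/2}\sum_{a\in(\fo/\fp^k)^\times}\int_{\Omega_\fp}1_{\fp^u\mid F(x)}\,\nu(x)^{1/2}\,1_{c\equiv-a\pi^{b_\fp}\nabla F(x)\bmod\fp^{u'}}\d x.
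\end{equation}
If $\fp\in\cS$, then $\nu(x)\ll p^{2m}$ on $\Omega_\fp$, and the cells in \eqref{e:gauss} have cost $1$. Thus $\mu_\fp(k)\ll p^{k-7m/2}\ll p^{-k/6}$.

Now let $\fp\notin\cS$. Let $\kappa_i(x)$ be the number of elementary divisors of $M(x)$ which are divisible by $\pi^i$, so that $\nu=p^{\kappa_1+\dots+\kappa_m}$. Put $\theta=u'-k/3$. If $u'=u+1$, we average \eqref{e:gauss} over the shifts $x+\pi^uz$. The last indicator function then becomes $p^{\kappa_1-9}$ times that of a coset of $\pi^uM(x)\fo_\fp^9+\fp^{u'}\fo_\fp^9$. This is a cell of cost $p^{(9-\kappa_1)(1-\theta)}$. Since $m=k/3-2\theta$, we obtain in all cases
\begin{equation}\label{e:mu}
\mu_\fp(k)\leq p^{-k/2}\int_{\fo_\fp^9}1_{\fp^u\mid F(x)}\,p^{\theta\kappa_1+(\kappa_1+\dots+\kappa_m)/2}\d x.
\end{equation}

We regard the measure as a probability and expose $x$ one digit at a time. We first show that, for $i\geq1$,
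\begin{equation}\label{e:digit}
\mathbb E\big(p^{\kappa_{i+1}}\bigm|x\bmod\fp^i\big)\ll p^3.
\end{equation}
Diagonalise the form $M(x)$ over $\fo_\fp$, and let $N$ be the span of the basis vectors whose diagonal entries are divisible by $\pi^i$. In $M(x+\pi^iz)$ the off-diagonal blocks are divisible by $\pi^i$. The inverse of the block complementary to $N$ has denominator at most $\pi^{i-1}$. The Schur complement on $N$ is therefore congruent to $\pi^i(A_0+M(z)|_N)$ modulo $\pi^{i+1}$, with $A_0$ independent of $z$. So $\kappa_{i+1}(x+\pi^iz)$ is the corank of $A_0+M(z)|_N$ modulo $\fp$. By Lemmas \ref{l:tangent} and \ref{l:rank}(i), the locus of $z$ where this corank equals $\kappa$ has dimension at most $12-\kappa$. It is defined by equations of bounded degree, so it has probability $O(p^{3-\kappa})$. This proves \eqref{e:digit}.

For $m\geq1$, let $E$ be the expectation of $1_{\fp^u\mid F}\,p^{(\kappa_2+\dots+\kappa_m)/2}$, given the class of $x$ in $\hat X(\FF_\fp)$. We write $C$ for constants depending only on $F$. In a non-singular class, each further power of $\fp$ divides $F(x)$ with conditional probability $p^{-1}$. Integrating out the digits beyond the $m$th, and then using Cauchy's inequality and \eqref{e:digit}, we get
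\[
E\leq p^{m-u}\big(p^{1-m}\cdot C^mp^{3(m-1)}\big)^{1/2}\leq C^kp^{2m-u-1}.
\]
In a singular class, the probability that $\fp^u\mid F(x)$ is at most $3p^{1-u/3}$. To see this, restrict to the lines $x+\pi sz$ with $F(z)$ a fixed unit, on which $F$ is a cubic in $s$ with leading coefficient $\pi^3F(z)$. Cauchy's inequality now gives
\[
E\leq C^kp^{3(m-1)/2}\min\{1,p^{(3-u)/6}\}.
\]
The case $m=0$ occurs only for $k=4$, and then we take $E=1$.

It remains to sum over the first digit. By Lemmas \ref{l:rank}, \ref{l:sigma} and \ref{l:strata}(iv), the classes in $\hat X(\FF_\fp)$ with $\kappa_1=\kappa$ have probability $O(p^{-\beta})$, where
\[
\beta=\begin{cases}
1,&\text{for non-singular classes with }\kappa\leq2,\\
\max\{2,\kappa-2\},&\text{for non-singular classes with }3\leq\kappa\leq8,\\
\max\{5,\kappa-1\},&\text{for singular classes with }\kappa\leq8,\\
9,&\text{for }\kappa=9,\text{ that is, for }x\equiv0.
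\end{cases}
\]
Let $s$ be the coefficient of $\kappa_1$ in the exponent in \eqref{e:mu}. The table gives $\max(s\kappa-\beta)$ and the resulting exponent of $p$ in \eqref{e:mu}, omitting the factor $\min\{1,p^{(3-u)/6}\}$ in the last row.
\[
\begin{array}{l|cccc}
&k=3u&k=4&k=3u+2&k=3u+1\geq7\\\hline
s&1/2&2/3&5/6&7/6\\
\text{maximum, non-singular}&0&2/3&4/3&10/3\\
\text{maximum, singular}&-2&-1&0&7/3\\\hline
\text{exponent, non-singular}&-u/2-1&-4/3&-u/2-2/3&-u/2-1/6\\
\text{exponent, singular}&-7/2&-3&-5/2&-7/6
\end{array}
\]
With that factor restored, every exponent is at most $-1-k/66$. Thus $\mu_\fp(k)\leq C^kp^{-1-k/66}$, which suffices since $p$ is large.
\end{proof}

\subsection{A geometric sieve}

Given $\fq$ and $c$, let $\fg$ be the product of the primes $\fp\notin\cS$ with $\fp\,\|\,\fq$ and $e_\fp(c)=0$. We call $\ff=\ff(\fq,c)=\fq/\fg$ the \emph{exceptional part} of $\fq$.

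\begin{lemma}\label{l:sieve}
Let $\Delta=1/200$, let $R\geq1$ and let $T\geq2R$. Let $\mathcal B\subset V^9$ be a box of size at most $R^{1/3}$ on which $|c|\leq T$. Then
\[
\sum_{\n\fq\sim R}\ \sum_{c\in\mathcal B\cap\fo^9}(\n\ff)^\Delta|S_\fq(c)|\ll T^\ve.
\]
\end{lemma}

\begin{proof}
We separate the $c$ according to the largest $e_0$ with $c\in Z_{e_0}(K)$. Let $Y$ be the closure of $Z_{e_0}(K)$, and let $j$ be its codimension.

We first choose coordinates. For a given $c$, a general matrix in $\mathrm{SL}_9(\ZZ)$ gives coordinates with the following properties.
\begin{itemize}
\item[(a)] The projection of $Y$ to the first $9-j$ coordinates is finite. For $e>e_0$, so is the projection of $Z_e$ to the first $9-j_e$ coordinates.
\item[(b)] For $e>e_0$ there is a polynomial $g_e\in\fo[c_1,\dots,c_{10-j_e}]$ which vanishes on $Z_e$ but not at $c$.
\end{itemize}
Indeed, (a) is Noether normalisation for cones. For (b), the cone over $Z_e-c$ has dimension at most $10-j_e$, and $0\notin Z_e-c$. So a general subspace of codimension $10-j_e$ misses $Z_e-c$. Thus the projection of $c$ is not in the projection of $Z_e$, which is closed by (a).

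The condition that every $g_e(c)\neq0$ is open, so finitely many choices of coordinates and polynomials serve for all $c$. We fix one of them. By (a), for $i>9-j_e$ the coordinate $c_i$ satisfies a monic equation on $Z_e$ over the earlier coordinates. These equations depend only on $F$, so we may assume that their coefficients are integral outside $\cS$.

Write $\fq=\fr\prod_{e\geq e_0}\fq_e$. Here $\fr$ consists of the powers $\fp^k\,\|\,\fq$ with $\fp\in\cS$ or $k\geq3$, and $\fq_e$ consists of the remaining powers with $e_\fp(c)=e$. If $S_\fq(c)\neq0$ then $\ff=\fr\prod_{e>0}\fq_e$, by Lemma \ref{l:free}. Fix $\fr$, and apply Lemma \ref{l:full} at the primes in $\cS$ and those dividing $\fr$. This confines $c$ to one cell at each of these primes. Let $w$ be the product of the costs of these cells. We also restrict to dyadic ranges $\n\fq_e\sim R_e$, with $\n\fr\prod R_e\asymp R$.

We now count the tuples $(c,(\fq_e)_{e>e_0})$, choosing $c_1,\dots,c_9$ in turn. Once $c_{10-j_e}$ is chosen, $\fq_e$ divides the non-zero number $g_e(c)^2$, so there are $O(T^\ve)$ choices for $\fq_e$. Each later coordinate then lies in $O(T^\ve)$ classes modulo the radical of $\fq_e$, whose norm is at least $R_e^{1/2}$. The cells confine $c_i$ to one class modulo an ideal $\fm_i$. Put $w_i=\max\{1,(\n\fr)^{1/3}/\n\fm_i\}$, so that $\prod w_i\leq w$ by \eqref{e:cost}. By \eqref{e:box}, the number of choices for $c_i$ is
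\[
\ll T^\ve\bigg(1+\frac{R^{1/3}}{\n\fm_i\prod_{e>e_0,\ i>10-j_e}R_e^{1/2}}\bigg)
\ll T^\ve w_iR_{e_0}^{1/3}\prod_{e>e_0,\ i\leq10-j_e}R_e^{1/3}.
\]
When $i>9-j$ there are only $O(1)$ choices, since $c\in Y$, and the factor $R_{e_0}^{1/3}$ can be dropped. The number of tuples is therefore
\[
\ll T^\ve wR_{e_0}^{(9-j)/3}\prod_{e>e_0}R_e^{(10-j_e)/3}.
\]

By Lemma \ref{l:free}, the local factors at $\fq_e$ contribute $O(T^\ve R_e^{-4+\lceil e\rceil/2})$ when $e>e_0$. Write $\fq_{e_0}=\fq'\fq''^2$ with $\fq'$ square-free. Its local factors contribute $O(T^\ve R_{e_0}^{-4+\lfloor e_0\rfloor/2}\n\fq'')$, and the sum of this over $\fq_{e_0}$ is $O(T^\ve R_{e_0}^{-3+\lfloor e_0\rfloor/2})$. Altogether we obtain
\[
T^\ve w\,R_{e_0}^{\lfloor e_0\rfloor/2-j/3}\prod_{e>e_0}R_e^{\lceil e\rceil/2-(2+j_e)/3}.
\]
The exponent of $R_{e_0}$ is $0$ if $e_0=0$. Otherwise it is at most $-1/6$, by Lemma \ref{l:strata}(iii). The other exponents are at most $-1/6$, by the definition of $j_e$. This absorbs the factor $\prod_{e>0}R_e^\Delta$. Finally we sum over the cells and over $\fr$. This produces the product of the sums $\sum_k\mu_\fp(k)p^{k\Delta}$ for $\fp\in\cS$ and $1+\sum_{k\geq3}\mu_\fp(k)p^{k\Delta}$ for $\fp\notin\cS$, which converges by Lemma \ref{l:full}.
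\end{proof}

\subsection{Cancellation between moduli}

Lemma \ref{l:sieve} saves a power when $\ff$ is large. When $\ff$ is small we must remove the factor $T^\ve$ and save a little more. Fix a sufficiently small $\eta>0$. By a \emph{cube} we mean a translate in $\fo^9$ of the set of vectors whose coordinates in a fixed $\ZZ$-basis lie in $[0,\lceil P^{1/4}\rceil)$.

\begin{lemma}\label{l:cancel}
Let $\cC$ be a cube, let $P^d\leq R\leq P^{2d}$, and let $|\gamma_\fq|\leq1$. Then
\[
\frac1{\#\cC}\sum_{c\in\cC}\Bigg|\sum_{\substack{\n\fq\sim R\\\n\ff(\fq,c)\leq P^\eta}}\gamma_\fq S_\fq(c)\Bigg|\ll R^{-3}(\log P)^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $\fp\notin\cS$ put $\lambda_\fp(c)=p^4S_\fp(1,c)1_{e_\fp(c)=0}$. Extend this multiplicatively to square-free ideals coprime to $\cS$. We have $|\lambda_\fp|\leq C$ for some constant $C$. Let $S_\ff^\sharp(c)$ be $S_\ff(c)$ if $\ff$ is its own exceptional part at $c$, and $0$ otherwise. The inner sum is
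\[
\sum_{\n\ff\leq P^\eta}S_\ff^\sharp(c)\sum_\fg\gamma_{\ff\fg}(\n\fg)^{-4}\lambda_\fg(c),
\]
where $\fg$ is square-free and coprime to $\ff$ and $\cS$, with $\n(\ff\fg)\sim R$.

By Lemmas \ref{l:strata}(ii) and \ref{l:free}, the mean values of $|S_\fp(1,c)|1_{e_\fp(c)>0}$ and $|S_\fp(2,c)|$ over $\fo_\fp^9$ are $O(p^{-9/2})$ and $O(p^{-8})$. In the cases covered by Lemma \ref{l:full}, the mean value of $|S_\fp(k,c)|$ is at most $p^{-3k}\mu_\fp(k)$. Hence
\begin{equation}\label{e:fsum}
\sum_\ff(\n\ff)^3\operatorname{mean}|S_\ff^\sharp|<\infty.
\end{equation}
The mean value of $S_\fp(1,c)$ is $p^{-9}(p-1)$, so that of $\lambda_\fp$ is $O(p^{-1/2})$.

When $\n\fm\leq P^{1/4}$, each class modulo $\fm$ contains a proportion $(\n\fm)^{-9}(1+O(\n\fm\,P^{-1/4}))$ of $\cC$. Fix $\ff$ and a class modulo $\fa\ff$, on which $S_\ff^\sharp$ is constant. Let $\mathbb E$ denote the average over the points of $\cC$ in this class, and put $U=2R/\n\ff$. By \eqref{e:fsum} it is enough to prove that
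\begin{equation}\label{e:goal}
\mathbb E\Big|\sum_{\n\fg\leq U}\beta_\fg\lambda_\fg(c)\Big|\ll U(\log P)^{-1/2}
\end{equation}
for any bounded coefficients $\beta_\fg$ supported on ideals coprime to $\fa\ff$.

Let $y=(\log P)^{2C+2}$ and $z=P^\eta$. For distinct primes $\fp,\fp'\nmid\fa\ff$ of norm at most $z$, equidistribution modulo $\fa\ff\fp\fp'$ gives
\[
\mathbb E(\lambda_\fp\overline{\lambda_{\fp'}})\ll(\n\fp\n\fp')^{-1/2}+P^{3\eta-1/4}\ll(\n\fp\n\fp')^{-1/2}.
\]
So a linear combination, with bounded coefficients, of the $\lambda_\fp$ with $\n\fp\leq\min\{z,U'\}$ has mean square $O(U')$.

For each $\fg$ having a prime factor with norm in $(y,z]$, choose one such factor and write $\fg=\fp\fh$. We fix $\fh$, use $|\lambda_\fh|\leq C^{\omega(\fh)}$, and apply Cauchy's inequality to the sum over $\fp$. These $\fg$ contribute
\[
\ll\sum_{\n\fh\leq U/y}\mu^2(\fh)C^{\omega(\fh)}(U/\n\fh)^{1/2}\ll Uy^{-1/2}(\log P)^C=\frac U{\log P}.
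\]
For the remaining $\fg$ we use $|\lambda_\fg|\leq C^{\omega(\fg)}$. From $\log U\leq U/\n\fg+\sum_{\fp\mid\fg}\log\n\fp$ and Chebyshev's estimate, their contribution is
\[
\ll\frac U{\log U}\prod_{\substack{\n\fp\leq U\\\n\fp\notin(y,z]}}\Big(1+\frac C{\n\fp}\Big)\ll\frac{U(\log\log P)^C}{\log P}.
\]
This proves \eqref{e:goal}.
\end{proof}

\section{Final deduction of Theorem \ref{t:main}}\label{s:end}

\subsection{The main term in Theorem \ref{t:asymp}}

We have $\ff(\fq,0)=\fq$. Lemma \ref{l:sieve} therefore shows that $\fS=\sum_\fq S_\fq(0)$ converges absolutely. Its Euler factor at $\fp$ is
\[
\lim_{k\to\infty}p^k\operatorname{meas}\{x\in\Omega_\fp:\fp^k\mid F(x)\},
\]
which is positive because $\Omega_\fp$ contains a non-singular zero of $F$. Hence $\fS>0$.

By Lemma \ref{l:I}, the integral $\fI=\int_VI(t,0)\d t$ converges absolutely. Since $F$ is a submersion on the support of $W$, Fourier inversion identifies $\fI$ with the integral of $W$ against the Leray measure on $F=0$. Hence $\fI>0$.

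By Lemma \ref{l:delta} and dominated convergence, the terms with $c=0$ in \eqref{e:poisson} tend to $D_K^{-4}\fS\fI$.

\subsection{The non-zero frequencies}

We restrict $\fq$ to one ideal class and to a range $\n\fq\sim R$, where $R\ll Q^d$ is a power of $2$. Put $z_\fq=R^{1/d}/q$, all of whose components have order $1$, and substitute $t=z_\fq\tau$. Write
\[
L=R^{1/d}/P,\qquad\cH=\cH(\tau),\qquad T_v=\max\{1,|\tau_v|\},\qquad\rho=R\cH/Q^d.
\]
We must show that $\sum_R\int_VE(R,\tau)\d\tau=o(1)$, where
\[
E(R,\tau)=\sum_\fq\sum_{c\neq0}\gamma_\fq(c)S_\fq(c),\qquad
\gamma_\fq(c)=|\nm z_\fq|\,p_\fq(z_\fq\tau)I(z_\fq\tau,z_\fq c/L).
\]
Lemmas \ref{l:delta} and \ref{l:I} give $\gamma_\fq(c)\ll\cM(c)$, with
\[
\cM(c)=(1+\rho)^{-A}\cH^{-7/6}\int_{|x|\ll1}\prod_{v\mid\infty}\bigg(1+\frac{|c_v/L-\tau_v\nabla F(x_v)|}{T_v^{2/3}}\bigg)^{-A}\d x.
\]
This majorant does not depend on $\fq$.

For fixed $x$, cover $V^9$ by translates of the box with radii $LT_v^{2/3}$, starting from the centre $L\tau\nabla F(x)$. This box has size $L^d\cH^{2/3}=R^{1/3}\rho^{2/3}$, so it is covered by $O((1+\rho)^6)$ boxes of size at most $R^{1/3}$. Apply Lemma \ref{l:sieve} to each of them and use the rapid decay of the integrand. We find that
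\[
\sum_\fq\sum_c(\n\ff)^\Delta|S_\fq(c)|\cM(c)\ll P^\ve\cH^{-7/6+\ve}.
\]
There are $O(\log P)$ values of $R$. Taking $\ve$ small in terms of $\eta$, we conclude that the terms with $\cH>P^\eta$ or $\n\ff>P^\eta$ contribute a negative power of $P$ in total.

Let $E'(R,\tau)$ be the sum of the remaining terms. For these we have
\begin{equation}\label{e:trivial}
S_\fq(c)\ll P^{6\eta}R^{-4},\qquad\cM(c)\ll\big(1+|c|/(LP^\eta)\big)^{-A},
\end{equation}
and $\tau$ lies in a set of measure $P^{O(\eta)}$. We note that
\begin{equation}\label{e:scale}
R^{-3}L^{9d}=(L^2/P)^{3d}=(R/Q^d)^6\ll1.
\end{equation}

Suppose first that $L\leq P^{1/3}$. The sum of $\cM(c)$ over $c\neq0$ is $O((LP^\eta)^{9d})$. Hence \eqref{e:trivial} and \eqref{e:scale} give $E'(R,\tau)\ll P^{-d+O(\eta)}$, which is satisfactory.

Suppose next that $L>P^{1/3}$. Then $R>P^d$, so the condition $\n\ff\leq P^\eta$ already excludes $c=0$. Partition $\fo^9$ into cubes $\cC$, and choose a point $c_\cC$ in each. The derivatives of $I(t,\xi)$ with respect to $\xi$ are bounded, so on $\cC$ we have
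\[
\gamma_\fq(c)-\gamma_\fq(c_\cC)\ll P^{1/4}/L\leq P^{-1/12}.
\]
By \eqref{e:trivial}, the cubes with $|c_\cC|>LP^{2\eta}$ are negligible. By \eqref{e:trivial} and \eqref{e:scale}, replacing $\gamma_\fq(c)$ by $\gamma_\fq(c_\cC)$ in the other cubes changes $E'(R,\tau)$ by $O(P^{-1/12+O(\eta)})$. This is again satisfactory.

We can now apply Lemma \ref{l:cancel} to each cube. Since $\cM$ varies by a bounded factor on a cube, the resulting bound is
\begin{align*}
\frac{R^{-3}}{(\log P)^{1/2}}\sum_\cC\#\cC\,\cM(c_\cC)
&\ll\frac{R^{-3}}{(\log P)^{1/2}}\int_{V^9}\cM(c)\d c\\
&\ll\frac{R^{-3}L^{9d}\cH^6}{(\log P)^{1/2}}\cdot\frac{\cH^{-7/6}}{(1+\rho)^A}
=\frac{\cH^{-7/6}}{(\log P)^{1/2}}\cdot\frac{\rho^6}{(1+\rho)^A}.
\end{align*}
For fixed $\tau$, the sum of $\rho^6(1+\rho)^{-A}$ over dyadic $R$ is bounded. Since $\cH^{-7/6}$ is integrable, the non-zero frequencies contribute $O((\log P)^{-1/2})$. This proves Theorem \ref{t:asymp}.

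\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that $X_\sm(K_v)\neq\emptyset$ for all $v$. By Lemma \ref{l:lines}, we may also assume \eqref{H}. Suppose that non-empty open sets $U_v\subset X_\sm(K_v)$ are given at finitely many places.

If $n=9$, we include the finite ones among these places in $\cS$. We choose the $W_v$ and $\Omega_\fp$ so that the zeros of $F$ which they detect lie over the $U_v$. Theorem \ref{t:asymp} then produces the required $K$-point.

Let $n\geq10$ and argue by induction. Lemma \ref{l:rank}(iii) gives $\dim\Sigma\leq n-5$. The restriction of $F$ to any hyperplane therefore has a singular cone of dimension at most $n-4$. A reducible cubic form in $n-1$ variables has a singular cone of dimension at least $n-3$, so every hyperplane section of $X$ is geometrically integral. The same holds modulo all but finitely many primes. By the Lang--Weil estimate and Hensel's lemma, there is a finite set of places outside which every $K$-hyperplane section has a smooth local point. Add these places to the given ones, with $U_v=X_\sm(K_v)$ at any new place.

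At each place in this set, choose a hyperplane which meets $X$ transversally at a point of $U_v$. Approximate these by a $K$-hyperplane $H$ which is transverse to all of $X_\sm$, as Bertini's theorem allows. Then $X\cap H$ has no singular $K$-point, so it is not a cone. It has smooth points everywhere locally, and these can be taken in $U_v$ at the chosen places. The induction hypothesis now applies to $X\cap H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
If $X$ is a cone, or is not geometrically integral, then it has a $K$-point. Otherwise, a singular $K_v$-point is a double point, and projection from it produces smooth $K_v$-points. So $X(K_v)\neq\emptyset$ implies $X_\sm(K_v)\neq\emptyset$. When $n\geq10$ we have $X(K_v)\neq\emptyset$ for every $v$, by \cite{Lewis}. Both assertions now follow from Theorem \ref{t:main}.
\end{proof}

\end{document}
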